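# The exact consistency strength of the failure of GCH everywhere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gitik and Jirattikansakul forced $2^\lambda=\lambda^{++}$ on a club subset of an inaccessible $\kappa$ without using an extender on $\kappa$. From a hypothesis of the same strength we force $2^\lambda=\lambda^{++}$ for *every* infinite $\lambda<\kappa$. The same holds for every finite gap, and for mixtures of gaps on stationary sets. Together with the Gitik–Mitchell lower bound, this determines the consistency strength of "GCH fails everywhere" and of "$2^\lambda=\lambda^{+n}$ for all infinite $\lambda$".

## 1. Introduction

An infinite cardinal $\lambda$ has *gap* $n$ if $2^\lambda=\lambda^{+n}$. For $2\le n<\omega$, an *$n$-extender on $\alpha$* is an $(\alpha,\alpha^{+n})$-extender $E$ whose ultrapower $j_E:V\to M_E$ satisfies $H(\alpha^{+n})\subseteq M_E$. A *$\gamma$-chain* is a sequence $\langle E_k:k<\gamma\rangle$ of extenders on one cardinal with $E_k\in M_{E_l}$ for $k<l$. Our hypothesis is:

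> $\mathsf H_n(\kappa)$: $\kappa$ is inaccessible, and for every $\gamma<\kappa$, stationarily many $\alpha<\kappa$ carry a $\gamma$-chain of $n$-extenders.

In core model notation, the requirement on $\alpha$ is $o(\alpha)\ge\alpha^{+n}+\gamma$. We write $\mathsf H_n(\mathrm{Ord})$ for the corresponding scheme about definable club classes.

### Previous results

*Failure everywhere.* Foreman and Woodin [FW] made GCH fail everywhere, starting from a supercompact cardinal. Woodin obtained fixed finite gaps in unpublished work; see also Cummings [C1]. The best published upper bound I know is due to Merimovich [Me]. He obtains gap $n$ everywhere below an inaccessible $\kappa$ from a $\kappa^{+n+1}$-strong cardinal, using a sequence of $\kappa^+$ many $n$-extenders on $\kappa$ itself. The lower bound that follows from Gitik–Mitchell [GMi] is only $\mathsf H_n$.

*No extender on $\kappa$.* Gitik and Merimovich [GMe] controlled the power function on clubs and stationary sets from hypotheses of this weaker kind. Gitik and Jirattikansakul [GJ] start from GCH and a coherent-sequence form of $\mathsf H_2(\kappa)$. They force a club $D\subseteq\kappa$ with gap $2$ on $D$ and GCH off $D$, preserving cardinals and the inaccessibility of $\kappa$. They also sketch a version with different gaps on stationary subsets of the club.

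### New results

**Theorem A.** *Assume GCH, $2\le n_0\le n_1<\omega$, and $\mathsf H_{n_1}(\kappa)$. There is a generic extension in which $\kappa$ is inaccessible and:*

1. *every infinite cardinal below $\kappa$ has a gap in $[n_0,n_1]$;*
2. *for each $n\in[n_0,n_1]$ and each regular $\delta<\kappa$, the cardinals of cofinality $\delta$ and gap $n$ form a stationary subset of $\kappa$.*

*In particular, GCH and $\mathsf H_n(\kappa)$ suffice to force $2^\lambda=\lambda^{+n}$ for all infinite $\lambda<\kappa$, with $\kappa$ inaccessible.*

**Theorem B.** *Let $2\le n<\omega$. The following are equiconsistent over ZFC:*

- *(1) GCH, and $\mathsf H_n(\kappa)$ for some $\kappa$;*
- *(2) there is an inaccessible $\kappa$ with $2^\lambda=\lambda^{+n}$ for all infinite $\lambda<\kappa$;*
- *(3) there is an inaccessible $\kappa$ with $2^\lambda\ge\lambda^{+n}$ for club many $\lambda<\kappa$.*

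*The following are also equiconsistent over ZFC:*

- *(1′) GCH and $\mathsf H_n(\mathrm{Ord})$;*
- *(2′) $2^\lambda=\lambda^{+n}$ for all infinite $\lambda$;*
- *(3′) $2^\lambda\ge\lambda^{+n}$ for all infinite $\lambda$.*

For $n=2$, statement (3′) says that GCH fails everywhere.

So the club $D$ of [GJ] can be the set of all infinite cardinals below $\kappa$, at no cost in consistency strength. Our forcing collapses cardinals. Over the core model $K$ this is unavoidable, since by [GMi] the new $\aleph_{\omega_2}$ must be measurable in $K$.

The hypothesis $\mathsf H_n(\kappa)$ is strictly weaker than Merimovich's. It follows from a $\kappa$-chain on $\kappa$, and it is $\Pi^1_1$, so the least $\kappa$ satisfying it is not even weakly compact.

Merimovich [Me] asked whether the cardinals can be partitioned into two stationary classes with gaps $2$ and $3$. The papers [GMe, GJ] partition a club in this way. Theorem A partitions all infinite cardinals, from the optimal hypothesis.

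As I recall, M. Golshani described the case $n=2$ of the second equiconsistency on MathOverflow as the goal of an unfinished project of Gitik and Merimovich. I know of no published proof.

### Method and credits

After a preparation, we force with small complete Boolean algebras, each of which forces an initial segment of the desired pattern. Using algebras as conditions is in the spirit of Viale [Vi]. Limits are taken by a version of Magidor forcing [Ma] in which conditions of the whole forcing are inserted between successive points. This last idea is from [GJ]. The main new ingredient is the ordering of the algebras by *generic retractions*, which lets the inserted conditions be controlled by guiding generics.

The preparation uses Woodin's surgery and transfer arguments and term forcing [C1, C2]. It also uses restrictions of Cohen generics as in [FH, Me], and an analysis of ultrapowers of Cohen forcing extending that of [BS]. The posets $Q(\mu,\nu)$ below are modelled on those of [Me].

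## 2. Preliminaries

Until Section 7, $V$ satisfies the hypotheses of Theorem A. In particular $\kappa$ is Mahlo. A poset is *$\tau$-closed* if decreasing sequences of length $<\tau$ have lower bounds. We use the following standard facts; see [C2].

**(F1)** Under GCH, an $n$-extender $E$ on $\alpha$ is coded by a subset of $\alpha^{+n}$, the model $M_E$ is closed under $\alpha$-sequences, and $\alpha^{+n}<j_E(\alpha)<\alpha^{+n+1}$. If $F$ is a longer extender on $\alpha$ with $H(\alpha^{+n})\subseteq M_F$, then $E=F{\restriction}\alpha^{+n}$ is an $n$-extender. The factor map $M_E\to M_F$ fixes every subset of $H(\alpha^{+n})$ in $M_E$.

**(F2)** (Easton) If $L$ is $\tau$-cc and $R$ is $\tau$-closed, then $R$ adds no $<\tau$-sequences of ordinals over $V^L$. Any two $V$-generic filters for $L$ and $R$ are mutually generic.

**(F3)** (Absorption) If $\tau$ is regular, $\chi^{<\tau}=\chi\geq\tau$, and $T$ is $\tau$-closed of size $\le\chi$, then $T\times\mathrm{Col}(\tau,\chi)$ is forcing equivalent to $\mathrm{Col}(\tau,\chi)$.

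For inaccessible $\mu<\kappa$, let $h(\mu)$ be the largest $n\in[n_0,n_1]$ such that $\mu$ carries an $n$-extender. If there is none, let $h(\mu)=n_0$. Put
$$\mu^*=\mu^{+h(\mu)},\qquad \theta_\mu=(\mu^*)^+ .$$
An extender $E$ on $\alpha$ is *suitable* if it is an $h(\alpha)$-extender and $j_E(h)(\alpha)=h(\alpha)$. When $n_0=n_1$, the function $h$ is constant and the next lemma is trivial.

**Lemma 2.1.** *For $n\in[n_0,n_1]$ and $\gamma<\kappa$, the set $S_{n,\gamma}$ of $\alpha<\kappa$ with $h(\alpha)=n$ that carry a $\gamma$-chain of suitable extenders is stationary.*

*Proof.* If $n=n_1$, take a $(1+\gamma)$-chain of $n_1$-extenders and discard its first member.

Suppose $n<n_1$. Stationarily many $\alpha>\gamma$ carry an $(n+1)$-extender $F$. Fix such an $\alpha$ and choose $F$ with $j_F(\alpha)$ least. Then $M_F$ contains all $n$-extenders on $\alpha$, and by (F1) it has no $(n+1)$-extender on $\alpha$. So $j_F(h)(\alpha)=n$. Call an $n$-extender $E$ on $\alpha$ *exact* if $j_E(h)(\alpha)=n$. By elementarity $E'=F{\restriction}\alpha^{+n}$ is exact.

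Solovay's argument shows that every $X\subseteq\alpha^{+n}$ lies in $M_E$ for some exact $E$. Otherwise $M_F$ has a counterexample, so $M_{E'}$ has one, say $X$. The factor map fixes $X$, so $X$ is a counterexample in $M_F$. This contradicts $X\in M_{E'}$.

We can therefore build a $\gamma$-chain of exact extenders by recursion. It lies in $M_F$, where its members are suitable. Thus $\alpha\in j_F(S_{n,\gamma})$, and $S_{n,\gamma}\cap\alpha$ is stationary in $\alpha$. The lemma follows. ∎

The same argument shows, under GCH, that every $\alpha$ carrying an $(n+1)$-extender satisfies $\mathsf H_n(\alpha)$.

## 3. The preparation

Let $\mathbb I$ be the Easton support iteration of length $\kappa$ that uses $\mathrm{Add}(\mu,\mu^*)$ at each inaccessible $\mu<\kappa$. We present this poset as the partial functions $\mu^*\times\mu\to\mu$ of size $<\mu$. Let $\mathbb E$ be the Easton *product*, over inaccessible $\mu<\kappa$, of
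$$\prod_{m=1}^{h(\mu)}\mathrm{Add}(\mu^{+m},\mu^{+(m+h(\mu))}).$$
Let $G$ be generic for $\mathbb P=\mathbb I\times\mathbb E$, and put $W=V[G]$. The subscripts $<\mu$ and $\le\mu$ denote the parts attached to inaccessibles $<\mu$ and $\le\mu$. The usual factor analysis with (F2) gives the following.

**(P1)** $\mathbb P$ is $\kappa$-cc and preserves cofinalities and inaccessibles. In $W$ we have $2^{\mu^{+m}}=\mu^{+(m+h(\mu))}$ for inaccessible $\mu<\kappa$ and $0\le m\le h(\mu)$.

**(P2)** $\mathbb P$ is a projection of $\mathbb P_{\le\mu}\times\mathbb S_\mu$, where $\mathbb S_\mu$ is the term forcing for the tail of $\mathbb I$ times the tail of $\mathbb E$. The poset $\mathbb P_{\le\mu}$ is $\theta_\mu$-cc of size $\mu^{+2h(\mu)}$. The poset $\mathbb S_\mu$ is $\mu'$-closed, where $\mu'$ is the next inaccessible.

**(P3)** Let $\alpha$ be Mahlo and let $g$ be the generic for $\mathrm{Add}(\alpha,\alpha^*)$. Then $\mathbb P_{<\alpha}$ is $\alpha$-cc. Sequences of ordinals in $W$ of length $<\alpha$ lie in $V[G_{<\alpha}]$. Those of length $\alpha$ lie in the $\alpha^+$-cc extension $V[G_{<\alpha}][g]$.

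Let $\mathcal T_\mu$ be the set of posets in $V_\kappa$ that are $\theta_\mu$-closed **in $V$**. It is closed under finite products and restriction below a condition, and it decreases as $\mu$ increases. By (P2) and (F2):

**(P4)** Members of $\mathcal T_\mu$ add no $\mu^*$-sequences of ordinals over $W$.

For inaccessibles $\mu<\nu<\kappa$, put $t=h(\mu)$. Let $\chi_i=\theta_\mu^{+i}$ for $i<t$, and $\chi_i=\nu^{+(i-t)}$ for $i\ge t$. Define, **in $V$**,
$$Q(\mu,\nu)=\mathrm{Col}(\chi_{t-1},{<}\nu)\times\prod_{m<t}\mathrm{Add}(\chi_m,\chi_{m+n_0}).$$
This poset belongs to $\mathcal T_\mu$ and has size $\nu^{+(n_0-1)}$. It is $\nu$-Knaster in $W$, by the $\Delta$-system lemma.

Let $U$ be a normal measure on $\alpha$. We make three definitions.

- $U$ is *correct* if $[v\mapsto Q(\mu,v)]_U=Q(\mu,\alpha)$ for all inaccessible $\mu<\alpha$.
- A *task* for $U$ is a function $u\mapsto T_u\times Q(\mu_u,\alpha)$, defined on a $U$-large set of inaccessibles, with $T_u\in\mathcal T_u\cap V_\alpha$ and $\mu_u\in[u,\alpha)$ inaccessible.
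- A *solution* of a task is a filter on its ultraproduct that is generic over the ultrapower by $U$.

**Lemma 3.1.** *Let $E$ be suitable on $\alpha$, with ultrapower $j:V\to M$. Let $\mathbb P^M=j(\mathbb P_{<\alpha})_{\le\alpha}$. Then $G^M=G_{\le\alpha}\cap\mathbb P^M$ is $M$-generic. In $V[G_{\le\alpha}]$ there is a correct normal measure $U$ on $\alpha$ such that $j_U$ extends $j$, $j_U(G_{<\alpha})_{\le\alpha}=G^M$, and every task for $U$ has a solution.*

*Proof.* Put $\lambda=\alpha^*$ and $\theta=(\lambda^+)^M$. By suitability, $\theta$ is $\theta_\alpha$ as computed in $M$.

*Step 1: $G^M$ is generic.* The poset $\mathbb P^M$ is a suborder of $\mathbb P_{\le\alpha}$. The only difference is that the factors of $\mathbb E$ at $\alpha$ are computed in $M$. A maximal antichain $A\in M$ involves a set $Z\in M$ of coordinates of these factors with $|Z|^M\le\lambda$. Since $H(\lambda)\subseteq M$, restricting these factors of any condition of $\mathbb P_{\le\alpha}$ to $Z$ gives a condition of $\mathbb P^M$. So $A$ is maximal in $\mathbb P_{\le\alpha}$.

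*Step 2: a universal generic.* In $M$, let $R$ be the full support product, over the regular $\sigma\in[\theta,j(\alpha)]$, of the posets of partial functions $j(\lambda)\to j(\alpha)$ of size $<\sigma$. We find an $M$-generic filter for $R$ in $V[G_{\le\alpha}]$.

Factor $j=\varphi\circ i$, where $i:V\to N$ is the ultrapower by the normal measure of $E$. Then $R=\varphi(\bar R)$ and $\lambda=\varphi(\bar\lambda)$ for the corresponding objects of $N$.

*Claim.* For each $m<\omega$, the ordinal $i(\alpha^{+m})$ can be partitioned into sets $J\in N$ with $|J|^N\le i(\alpha)$, so that $i(x)$ meets at most $\alpha$ pieces whenever $x\in[\alpha^{+m}]^{\le\alpha}$.

For $m=0$, use one piece. For the inductive step, $i(\alpha^{+(m+1)})$ is the disjoint union of the intervals $I_\delta=[\sup i''\delta,\,i(\delta))$ for $\delta<\alpha^{+(m+1)}$. If $i(x)$ meets $I_\delta$, then $x\cap\delta$ is cofinal in $\delta$, and this happens for at most $\alpha$ many $\delta$. Choose injections $f_\delta:\delta\to\alpha^{+m}$, and subdivide $I_\delta$ by pulling back the previous partition along $i(f_\delta)$. This map sends $i(x)\cap I_\delta$ into $i(f_\delta''(x\cap\delta))$, which meets at most $\alpha$ of the previous pieces. The claim follows.

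Take such a partition of $i(\lambda)$. It has at most $\lambda$ pieces. The support of a condition of $\bar R$ has $N$-size at most $i(\alpha)$, so it lies in some $i(x)$ with $|x|\le\alpha$. Also $N$ is closed under $\alpha$-sequences. Hence, in $V$, $\bar R$ is the $\le\alpha$-support product of its restrictions to the pieces.

Each restriction is $\alpha^+$-closed and has size at most $|i(\alpha^+)|=\alpha^+$. By (F3), applied to each factor, $\mathrm{Add}(\alpha^+,\lambda)$ adds a $V$-generic filter for $\bar R$. So there is one, $\bar H$, in $V[G_{\le\alpha}]$.

Let $D=j(f)(s)$ be dense open in $R$, with $s\in[\lambda]^{<\omega}$. Let $\bar D$ be the intersection of those $i(f)(s')$, for $s'\in[\bar\lambda]^{<\omega}$, that are dense open in $\bar R$. Since $\bar R$ is $\bar\lambda^+$-closed in $N$, the set $\bar D$ is dense. Moreover $\varphi(\bar D)\subseteq D$. So $\varphi''\bar H$ generates an $M$-generic filter on $R$.

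In $M$ we have $R\cong R\times R$. We thus obtain an $M$-generic $H_0\times H_1$ for $R\times R$. By (F2) in $M$, it is mutually generic with $G^M$.

*Step 3: lifting $j$.* In $M$, the poset $j(\mathbb P_{<\alpha})$ is a projection of $\mathbb P^M\times\mathbb S$, where $\mathbb S$ is $\theta$-closed of size $j(\alpha)$. By (F3), $H_0$ yields a generic for $\mathbb S$. So $j$ lifts to $V[G_{<\alpha}]$, with $j(G_{<\alpha})\in M[G^M][H_0]$ extending $G^M$.

Let $M_1$ be the extension of $M$ by the $j(\mathbb I_{<\alpha})$-part of this generic, and let $\mathbb C=\mathrm{Add}(j(\alpha),j(\lambda))^{M_1}$. In $M$ there are $j(\alpha)$ nice $j(\mathbb I_{<\alpha})$-names for ordinals below $j(\alpha)$. So we can regard the factor $\sigma=j(\alpha)$ of $H_0$ as a generic function from $j(\lambda)\times j(\alpha)$ to these names. Evaluating the names gives a function $f$ that is $\mathbb C$-generic over $M_1$. Indeed, by the $j(\alpha)$-cc, every name for a condition of $\mathbb C$ can be strengthened to one whose domain is a fixed set in $M$.

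Change $f$ to $f'$ by setting
$$f'(j(\xi),\eta)=g(\xi,\eta),\qquad f'(j(\xi),\alpha)=\xi\qquad(\xi<\lambda,\ \eta<\alpha).$$
A *variant* of $p\in\mathbb C$ is a condition obtained by changing at most $\alpha$ of its values to ordinals below $\lambda$. The domain of any $p$ lies in $j(x)\times j(\alpha)$ for some $x\in[\lambda]^{\le\alpha}\cap V$, and $j{\restriction}x$ and $g$ belong to $M_1$. So for $p\subseteq f$, the function $f'{\restriction}\operatorname{dom}p$ is a variant of $p$.

Let $D\in M_1$ be dense open in $\mathbb C$. Each $p$ has fewer than $j(\alpha)$ variants. By closure, there is $q\le p$ with $p'\cup(q\setminus p)\in D$ for every variant $p'$ of $p$. Repeating this $\alpha^+$ times and taking the union gives a condition all of whose variants are in $D$. Such conditions are therefore dense, and so $f'$ is $M_1$-generic. By (F2) in $M_1$, it is generic over $M[j(G_{<\alpha})]$.

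Hence $j$ lifts to $V[G_{<\alpha}][g]$ with $j(g)=f'$. Every $\xi<\lambda$ now has the form $j(F)(\alpha)$. So the lift is the ultrapower by $U=\{X\subseteq\alpha:\alpha\in j(X)\}$. By (P3), $U$ is a normal measure in $V[G_{\le\alpha}]$, and $j_U$ extends the lift. It is correct because $H(\lambda)^V\subseteq M$.

*Step 4: solutions.* The ultraproduct of a task has the form $T\times Q(\mu,j(\alpha))^M$. Here $\mu\ge\alpha$, and in $M$ the poset $T$ is $\theta$-closed of size $<j(\alpha)$. By (P3) and the chain condition, its maximal antichains in the ultrapower lie in $M[j(G_{<\alpha})]\subseteq M[G^M][H_0]$.

In $M$, this poset embeds completely into the completion of $R$. To see this, use $R\cong R\times R$. The Cohen factors are projections of factors of the first copy, and the product of $T$ with the collapse is absorbed by the second copy, by (F3). So $H_1$ yields a solution. ∎

**Proposition 3.2.** *Let $\gamma$ be a limit ordinal and $\gamma<\alpha\in S_{n,\gamma}$. In $W$ there are distinct correct normal measures $U_k$ ($k<\gamma$) on $\alpha$ with the following property. Every task for $U_k$ has a solution $H$ such that $U_k,H\in\mathrm{Ult}(W,U_l)$ for all $l\in(k,\gamma)$.*

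*Proof.* Let $\langle E_k:k<\gamma\rangle$ be a chain of suitable extenders, with ultrapowers $j_k:V\to M_k$. Put $K_k=j_k(V_\alpha)[G^{M_k}]$. This is a transitive model of ZFC, and by (P3) it is closed under $\alpha$-sequences in $W$. For $k<l$ we have $j_k(V_\alpha)\in j_l(V_\alpha)$ and $G^{M_k}=G^{M_l}\cap\mathbb P^{M_k}$. So $K_k\subseteq K_l$.

Lemma 3.1 uses only GCH, $h{\restriction}(\alpha+1)$, the extender, and the generic for $\mathbb P_{\le\alpha}$. Apply it to the ground model $j_{k+1}(V_\alpha)$, the extender $E_k$, and the generic $G^{M_{k+1}}$. This gives $U_k$ and the solutions of all its tasks inside $K_{k+1}$. By closure under $\alpha$-sequences, they keep their properties in $W$. The lemma also gives $K_k\subseteq j_{U_k}(W_\alpha)$.

Thus $K_{k+1}\subseteq K_l\subseteq\mathrm{Ult}(W,U_l)$ for $k<l$. The measures are distinct because no measure belongs to its own ultrapower. ∎

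## 4. The main forcing

From now on we work in $W$. Boolean algebras are nontrivial, and complete homomorphisms need not be injective. We write $B|b$ for the algebra below $b$, and $c\leftrightarrow d$ for the Boolean biconditional.

**Definition 4.1.** Let $e:B\to B'$ be a complete homomorphism of complete Boolean algebras, let $\mu<\kappa$ be inaccessible, and let $0<a\in B$.

A *$\mu$-retraction onto $a$* is a Boolean homomorphism $r:B'\to B|a$, possibly in a generic extension, such that $r(e(x))=x\wedge a$ for all $x\in B$, and $r$ preserves the join of every family in $W$ of size $\le\mu^*$.

The map $e$ is *$\mu$-tame* if for every nonzero $b\in B'$ there are a nonzero $a\in B$ and $T\in\mathcal T_\mu$ such that $T$ forces: there is a $\mu$-retraction $r$ onto $a$ with $r(b)=a$.

By (P4), such an $r$ maps families in $W$ of size $\le\mu^*$ to families in $W$.

**Lemma 4.2.** *If $e$ is $\mu$-tame and $G'$ is $B'$-generic, then $W[G']$ and $W[e^{-1}G']$ have the same subsets of $\mu^*$.*

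*Proof.* Let $\dot X$ name a subset of $\mu^*$, and let $b>0$. Take $a,T,r$ for $b$. Put $c_\xi=[\![\xi\in\dot X]\!]$ and $a_\xi=r(c_\xi)$. The sequence $\langle a_\xi:\xi<\mu^*\rangle$ is in $W$. The element $b\wedge\bigwedge_\xi(c_\xi\leftrightarrow e(a_\xi))$ is nonzero, since $r$ maps it to $a$. It forces $\dot X=\{\xi:e(a_\xi)\in\dot G'\}$. ∎

**Definition 4.3.** A *condition* of $\mathbb F$ is a triple $p=(\mu_p,B_p,x_p)$ such that:

- $\mu=\mu_p<\kappa$ is inaccessible; it is the *height* of $p$;
- $B_p\in H(\theta_\mu)$ is a $\mu^+$-cc complete Boolean algebra;
- $x_p$ is a surjection from an ordinal $\delta_p<\theta_\mu$ onto $B_p$; it is the *labelling*;
- $B_p$ forces that $\mu$ is a cardinal and that every infinite cardinal below $\mu$ has a gap in $[n_0,n_1]$.

Put $q\le p$ if $\mu_q\ge\mu_p$, $\delta_q\ge\delta_p$, and $x_p(\xi)\mapsto x_q(\xi)$, for $\xi<\delta_p$, defines a $\mu_p$-tame complete homomorphism $e_{pq}:B_p\to B_q$.

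The labelling serves only to make $e_{pq}$ unique. We tacitly replace algebras by isomorphic copies in $H(\theta_\mu)$. For $0<b\in B_p$, let $p|b$ be the condition with algebra $B_p|b$ and labels $x_p(\xi)\wedge b$.

By (P1), the chain condition, and $|B_p|\le\mu^*$, the algebra $B_p$ preserves cardinals $\ge\mu$ and forces
$$2^{\mu^{+m}}=\mu^{+(m+h(\mu))}\qquad(0\le m\le h(\mu)).\tag{4.1}$$

**Lemma 4.4.**

- *(a) The relation $\le$ is a preorder.*
- *(b) $p|b\le p$. If $q\le p$ and $e_{pq}(b)>0$, then $q|e_{pq}(b)\le p|b$.*
- *(c) If $q|b_\iota\le p$ for every member $b_\iota$ of a maximal antichain of $B_q$, then $q\le p$.*
- *(d) A nonempty family of at most $\mu$ conditions $q_\iota$ of height $\mu$ has a "sum". This is a condition $q$ of height $\mu$ with $B_q=\prod_\iota B_{q_\iota}$ and $q|1_\iota\le q_\iota$ via the canonical isomorphism, where $1_\iota$ is the unit of the $\iota$-th factor.*

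*Proof.* (a) Reflexivity is the case $b=1$ of (b). Let $s\le q\le p$ and $0<b\in B_s$. Take $a',T',r'$ for $e_{qs}$ and $b$. Then take $a,T,r$ for $e_{pq}$ and $a'$. The product $T\times T'\in\mathcal T_{\mu_p}$ forces that $r\circ r'$ is as required.

(b) For $0<b'\le b$, use the retraction $y\mapsto y\wedge b'$. For the second assertion, let $0<b'\le e_{pq}(b)$ and take $a,T,r$ for $b'$. Then $a=r(b')\le b\wedge a$, so $a\le b$. Restrict $r$ to $B_q|e_{pq}(b)$.

(c) The join of the given homomorphisms is complete and preserves labels. Given $b>0$, choose $\iota$ with $b\wedge b_\iota>0$. Follow the map $y\mapsto y\wedge b_\iota$ by a retraction for $b\wedge b_\iota$.

(d) The product is $\mu^+$-cc and has size at most $(2^\mu)^\mu=\mu^*$. Below $\sup_\iota\delta_{q_\iota}$, label it coordinatewise, using $0$ for undefined labels. Then append an enumeration of the product. ∎

**Lemma 4.5.** *Let $p$ have height $\mu$, let $\nu\in(\mu,\kappa)$ be inaccessible, and let $Q=Q(\mu,\nu)$. The completion $B'$ of $(B_p\setminus\{0\})\times Q$ is $\nu$-cc. It is the algebra of a condition $p[\nu]\le p$ of height $\nu$, where the homomorphism is the canonical embedding. Each $W$-generic $H\subseteq Q$ defines a $\mu$-retraction onto $1$ by*
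$$r_H(c)=x\iff\exists y\in H\ \ y\le(c\leftrightarrow x).$$

*Proof.* Fix $c\in B'$. For each nonzero $a\in B_p$, consider the $y\in Q$ such that either $(a,y)$ decides $c$, or no $(a,y')$ with $y'\le y$ does. These $y$ form a dense open set. By (P4), the intersection of these sets is dense.

For $y$ in the intersection, densely many $a$ are such that $(a,y)$ decides $c$. Hence $y\le(c\leftrightarrow x)$ for a unique $x\in B_p$. So $r_H$ is well defined. By (P4) again, a single $y\in H$ works for any given $\mu^*$ many elements $c$, so $r_H$ is a $\mu$-retraction. If $(a,y)\le b$, then the poset $Q$ below $y$ and the map $c\mapsto r_H(c)\wedge a$ witness tameness at $b$.

The algebra $B'$ is $\nu$-cc and has size $\nu^{+(n_0-1)}$. Label it by appending an enumeration to the labels of $p$.

It remains to compute the gaps. Use the notation $t,\chi_i$ from the definition of $Q$. By Lemma 4.2, passing from $B_p$ to $B'$ adds no subsets of $\mu^*$. So it preserves the cardinals up to $\chi_0=\theta_\mu$ and the gaps below $\mu$.

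A copy of $B_p$ lies in $V[G_{\le\mu}]$. For $m<t-1$, the whole extension of $V$ is therefore contained in an extension by the product of
$$(\mathbb P_{\le\mu}*\dot B_p)\times\prod_{i\le m}\mathrm{Add}(\chi_i,\chi_{i+n_0})$$
with a $\chi_m^+$-closed poset. The displayed poset is $\chi_m^+$-cc and has a dense subset of size $\max(\chi_{t-1},\chi_{m+n_0})$. By (F2) and GCH in $V$, the cardinal $\chi_{m+1}$ is preserved and $2^{\chi_m}$ is at most this maximum. Equality holds, because of the Cohen sets and because $2^{\mu^*}=\chi_{t-1}$.

Finally $\nu$ becomes $\chi_{t-1}^+$. Counting names gives $2^{\chi_{t-1}}=\nu^{+(n_0-1)}=\chi_{t-1+n_0}$.

So $\chi_m$ has gap $\max(n_0,t-1-m)$ for $m<t$. By (4.1), the cardinals in $[\mu,\mu^*]$ have gap $t$. All these gaps lie in $[n_0,n_1]$. ∎

The forcing $\mathbb F$ is nonempty. If $\nu$ is the least inaccessible, then $\mathbb P$ is $\nu$-closed, and the same computation shows that
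$$\mathrm{Col}(\aleph_{n_0-1},{<}\nu)\times\prod_{m<n_0}\mathrm{Add}(\aleph_m,\nu^{+m})$$
gives a condition of height $\nu$.

**Lemma 4.6.** *Let $p$ have height $\mu$, and let $D\subseteq\mathbb F$ be dense open. There is $\tilde p\le p$ such that $\tilde p|b\in D$ for densely many $b\in B_{\tilde p}$, and some $T\in\mathcal T_\mu$ forces that $e_{p\tilde p}$ has a $\mu$-retraction onto $1$.*

*Proof.* For $q\le p$, let $a_q\in B_p$ be the complement of the largest element of the kernel of $e_{pq}$. If $q\le p|a$, then $0<a_q\le a$. So there are at most $\mu$ conditions $q_\iota\le p$ in $D$ such that the $a_{q_\iota}$ form a maximal antichain.

Take an inaccessible $\nu<\kappa$ above their heights, and let $\tilde p$ be the sum of the $q_\iota[\nu]$. By Lemma 4.4, $\tilde p\le p$, and $\tilde p|b\in D$ whenever $0<b\le1_\iota$. The map $e=e_{p\tilde p}$ is injective.

For $0<x\in B_p$, tameness at $e(x)$ gives a retraction onto some $a\le x$. So there is a maximal antichain $\{a_\eta\}$ of $B_p$, with posets $T_\eta\in\mathcal T_\mu$ forcing retractions $r_\eta$ onto $a_\eta$. By (F3), a large enough collapse $T=\mathrm{Col}(\theta_\mu,\chi)^V\in\mathcal T_\mu$ adds $W$-generics for all the $T_\eta$. Then $c\mapsto\bigvee_\eta r_\eta(c)$ is the required retraction. ∎

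## 5. Capturing dense sets

**Proposition 5.1.** *Let $p\in\mathbb F$, let $n\in[n_0,n_1]$, and let $\gamma<\kappa$ be a limit ordinal. Let $D_{k,\xi}\subseteq\mathbb F$ be dense open for $k<\gamma$ and $\xi<\kappa$. Then there is $q\le p$, of height $\alpha>\gamma$ with $h(\alpha)=n$, such that $B_q$ forces the following.*

*There is an increasing sequence $\langle u_k:k<\gamma\rangle$, cofinal in $\alpha$, such that for each $k$ there are $b$ in the generic ultrafilter and $q'\in D_{k,u_k}$ of height $<\alpha$ with $q|b\le q'$.*

The proof occupies this section.

### 5.1. The recursion

For each condition $s$ and each $k<\gamma$, apply Lemma 4.6 to $s$ and $D_{k,\mu_s}$. Fix the resulting extension, poset, and name for a retraction. By (P1), $S_{n,\gamma}$ is stationary in $W$. So we can choose $\alpha\in S_{n,\gamma}$ above $\gamma$ and $\mu_p$ such that $W_\alpha$ is closed under these choices.

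Take $\langle U_k:k<\gamma\rangle$ from Proposition 3.2. Fix pairwise disjoint sets $Y_k\in U_k$ of inaccessibles above $\gamma$ and $\mu_p$.

By recursion on $l\le\gamma$ we construct:

- a set $X_l$, with $X_l\subseteq Y_l$ and $X_l\in U_l$ for $l<\gamma$, and $X_\gamma=\{\alpha\}$;
- for each $w\in X_l$, a condition $p_w\le p$ of height $w$, with algebra $B_w$;
- commuting complete homomorphisms $\mathbb B_k\to\mathbb B_l$ for $k<l$, where $\mathbb B_l=\prod_{w\in X_l}B_w$.

We suppress these homomorphisms. For $c\in\mathbb B_k$ and $w\in X_l$, we write $c(w)$ for the $w$-coordinate of the image of $c$. For $u\in X_k$, we identify $B_u$ with the corresponding factor of $\mathbb B_k$ and write $1_u$ for its unit. For $A\subseteq X_k$, put $1_A=\bigvee_{u\in A}1_u$.

For $k<l$, $u\in X_k$, $w\in X_l$ and $c\in\mathbb B_k$, we require:

**(I1)** $c(w)$ depends only on $c{\restriction}w$.

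**(I2)** If $1_u(w)>0$, then $p_w|1_u(w)\le p_u$, via the map $b\mapsto b(w)$.

*Level $0$.* Put $X_0=Y_0$ and $p_u=p[u]$.

*Level $k+1$.* For $u\in X_k$, let $\tilde p_u,T_u,\dot r_u$ be the objects fixed for $p_u$ and $k$. Let $\mu_u\in[u,\alpha)$ be the height of $\tilde p_u$. For inaccessible $v>\mu_u$, let $B_{uv}$ be the algebra of $\tilde p_u[v]$.

Let $X_{k+1}$ consist of the $v\in Y_{k+1}$ that exceed some $\mu_u$. Let $p_v$ be the sum of the conditions $\tilde p_u[v]$ for $u\in X_k$ with $\mu_u<v$. An element $c\in\mathbb B_{k+1}$ is thus a function with values $c(u,v)\in B_{uv}$. The maps $B_u\to B_{uv}$ induce $\mathbb B_k\to\mathbb B_{k+1}$. Requirement (I1) is clear. Requirement (I2) and $p_v\le p$ follow from Lemma 4.4.

### 5.2. Systems

Let $l\le\gamma$ be a limit, and suppose all levels below $l$ have been built. For inaccessible $\rho\in(\gamma,\alpha]$, put $\mathbb B^\rho_k=\prod_{u\in X_k\cap\rho}B_u$. By (I1), the homomorphisms restrict to these algebras.

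We now define an *$l$-system at $\rho$*. Inductively, every $w\in X_m$, for limit $m<l$, has been assigned an $m$-system $\langle U^w_k,F^w_k:k<m\rangle$ at $w$. An $l$-system at $\rho$ is a sequence $\langle U^\rho_k,F^\rho_k:k<l\rangle$ satisfying (S1)–(S6) below for all $k<l$. Here $d\in\mathbb B^\rho_k$ is called *$k$-positive* if $d(u)>0$ for $U_k^\rho$-almost all $u$.

**(S1)** $U^\rho_k$ is a correct normal measure on $\rho$ containing $X_k\cap\rho$, and $\mu_u<\rho$ for all $u\in X_k\cap\rho$.

**(S2)** $F^\rho_k$ is a filter on $\mathbb B^\rho_{k+1}$ containing $1_A$ for every $A\subseteq X_k$ in $U^\rho_k$.

**(S3)** If $c_\xi\in F^\rho_k$ for $\xi<\rho$, then the diagonal meet $(u,v)\mapsto\bigwedge_{\xi<u}c_\xi(u,v)$ is in $F^\rho_k$.

**(S4)** If $d$ is $k$-positive and $c\in F^\rho_k$, then $c\wedge d$ is $(k+1)$-positive.

**(S5)** For each $c\in\mathbb B^\rho_{k+1}$ there is $d\in\mathbb B^\rho_k$ with $(c\leftrightarrow d)\in F^\rho_k$.

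**(S6)** For limit $m\in(k,l)$, we have $A\in U^\rho_k$ iff $A\cap w\in U^w_k$ for $U^\rho_m$-almost all $w$. Likewise $c\in F^\rho_k$ iff $c{\restriction}w\in F^w_k$ for $U^\rho_m$-almost all $w$.

By (S2) and (S3), each $F^\rho_k$ is $\rho$-complete.

For $u\in X_k\cap\rho$, the ultraproduct of the algebras $B_{uv}$ by $U^\rho_{k+1}$ is canonically $B_{u\rho}$. This follows from correctness, since the ultrapower contains all antichains of the underlying $\rho$-cc poset. So we have a homomorphism
$$\pi_u:\mathbb B^\rho_{k+1}\to B_{u\rho},\qquad \pi_u(c)=[v\mapsto c(u,v)]_{U^\rho_{k+1}}.$$
It preserves joins of fewer than $\rho$ elements, and $\pi_u(d)=d(u)$ for $d\in\mathbb B^\rho_k$. By normality,
$$c\text{ is }(k+1)\text{-positive}\iff \pi_u(c)>0\text{ for some }u\in X_k\cap\rho.\tag{5.1}$$

**Lemma 5.2.** *Once level $k+1$ is built, there is a filter $F_k$ that satisfies (S2)–(S5) at $\alpha$, for the measures $U_k$ and $U_{k+1}$, and belongs to $\mathrm{Ult}(W,U_l)$ whenever $k+1<l<\gamma$.*

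*Proof.* By Lemma 4.5 and the choice of $\dot r_u$, the poset $T_u\times Q(\mu_u,\alpha)$ adds a $u$-retraction $B_{u\alpha}\to B_u$ onto $1$. Let $H$ solve this task for $U_k$, as in Proposition 3.2. By Łoś's theorem, $H$ yields a retraction
$$r:[u\mapsto B_{u\alpha}]_{U_k}\longrightarrow[u\mapsto B_u]_{U_k}$$
that preserves meets of $\alpha$-sequences. For $c\in\mathbb B_{k+1}$, put $\hat c=[u\mapsto\pi_u(c)]_{U_k}$. Define
$$F_k=\{c\in\mathbb B_{k+1}:r(\hat c)=1\}.$$

For $d\in\mathbb B_k$ we have $r(\hat d)=[d]_{U_k}$, which gives (S2). If $c$ is the diagonal meet of the $c_\xi$, then $\hat c=\bigwedge_{\xi<\alpha}\hat c_\xi$ by normality, which gives (S3). In (S4) we have $r(\widehat{c\wedge d})=[d]_{U_k}>0$, so (5.1) applies. For (S5), let $d$ represent $r(\hat c)$.

Explicitly, $c\in F_k$ iff there are $[u\mapsto(t_u,y_u)]_{U_k}\in H$ and $b_u\in B_{\tilde p_u}$ such that, for $U_k$-almost all $u$,
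$$t_u\Vdash\dot r_u(b_u)=1\quad\text{and}\quad b_u\wedge y_u\le\pi_u(c).$$
The model $\mathrm{Ult}(W,U_l)$ is closed under $\alpha$-sequences and contains $U_k$, $U_{k+1}$, $H$ and the posets $Q(\mu,\alpha)$. So it computes $F_k$ by this formula. ∎

We fix $F_k$ when level $k+1$ is built. At a limit $l\le\gamma$, the sequence $\mathcal S=\langle U_k,F_k:k<l\rangle$ is an $l$-system at $\alpha$. Clause (S6) holds because of the choices made at earlier limit stages, which we now describe.

Suppose $l<\gamma$. Then $\mathcal S\in\mathrm{Ult}(W,U_l)$. This model contains $W_{\alpha+1}$, and the image of the construction so far agrees with the original below $\alpha$. Since $U_l$ is correct, the model also has the right posets $Q(\mu,\alpha)$. So it satisfies that $\mathcal S$ is an $l$-system at $\alpha$.

Let $w\mapsto\mathcal S^w$ represent $\mathcal S$. Let $X_l\in U_l$ be the set of $w\in Y_l$ such that $\mathcal S^w$ is an $l$-system at $w$, and assign $\mathcal S^w$ to $w$. By Łoś's theorem, this secures (S6) at $\alpha$ for $m=l$.

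If $l=\gamma$, assign $\mathcal S$ to $\alpha$. In both cases it remains to construct $p_\rho$, for $\rho\in X_l$, from its system.

### 5.3. The forcing of a system

Fix $\rho\in X_l$ and drop the superscript $\rho$. By induction, the lemmas of this subsection hold at all points of earlier limit levels.

A *constraint on $[k,m)$* is a sequence $C=\langle C_i:k\le i<m\rangle$ with $C_i\in F_i$. Constraints are closed under coordinatewise meets of fewer than $\rho$ members, and under coordinatewise diagonal meets.

**Lemma 5.3.** *Let $k\le m<l$, and compute meets in $\mathbb B_m$.*

- *(a) If $d$ is $k$-positive and $C$ is a constraint on $[k,m)$, then $d\wedge\bigwedge C$ is $m$-positive.*
- *(b) For each $c\in\mathbb B_m$ there are $d\in\mathbb B_k$, a constraint $C$ on $[k,m)$, and $A\subseteq X_m$ in $U_m$ such that $1_A\wedge\bigwedge C\le(c\leftrightarrow d)$.*

*Proof.* We use induction on $m$. The case $m=k$ is trivial.

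Let $m=i+1$. Part (a) follows from (S4). For (b), use (S5) to find $c'\in\mathbb B_i$ with $(c\leftrightarrow c')\in F_i$. Take $d,C,A$ for $c'$, and append $C_i=1_A\wedge(c\leftrightarrow c')$ to $C$.

Let $m$ be a limit. For (a), by (S6), for $U_m$-almost all $w$, the element $d{\restriction}w$ is $k$-positive at $w$ and $\langle C_i{\restriction}w\rangle$ is a constraint at $w$. By Lemma 5.4(b) at $w$, their meet in $B_w$ is nonzero.

For (b), apply Lemma 5.5 at each $w\in X_m\cap\rho$ to $c(w)$. This gives $d^w$ and $C^w$. For each $u$, the value $d^w(u)$ is constant for almost all $w$, since $|B_u|<\rho$. The same holds for the coordinates of each $C_i^w$. By normality, there are $d$ and $C$ such that $d{\restriction}w=d^w$ and $C_i{\restriction}w=C^w_i$, for all $i$ and all $w$ in some $A\in U_m$. By (S6), $C$ is a constraint. ∎

Let $P$ consist of the triples $s=(k,d,C)$, where $k<l$, the element $d\in\mathbb B_k$ is $k$-positive, and $C$ is a constraint on $[k,l)$. We call $k$ the *level* of $s$. For $m\in[k,l)$, put
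$$s_m=d\wedge\bigwedge_{k\le i<m}C_i\in\mathbb B_m.$$
Order $P$ by letting $(k',d',C')\le s$ iff $k'\ge k$, $d'\le s_{k'}$, and $C'_i\le C_i$ for all $i\ge k'$. By Lemma 5.3(a), the triple $(m,s_m,C{\restriction}[m,l))$ is an extension of $s$. Let $B=B_\rho$ be the completion of $P$.

**Lemma 5.4.**

- *(a) A $P$-generic filter induces generic ultrafilters on all the $\mathbb B_k$, compatible with the homomorphisms between them. Hence there are commuting complete homomorphisms $\mathbb B_k\to B$.*
- *(b) In $B$, a triple $(k,d,C)\in P$ equals $d\wedge\bigwedge C$. In particular this meet is nonzero.*
- *(c) Among any $\rho^+$ many $(m+1)$-positive elements, two have $(m+1)$-positive meet. Hence $B$ is $\rho^+$-cc and $|B|\le\rho^*$.*

*Proof.* (a) Put $c\in\mathbb B_k$ into the $k$-th filter if some $(m,d,C)$ in the generic has $m\ge k$ and $d\le c$. These are proper filters, compatible with the homomorphisms.

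Let $\mathcal A\subseteq\mathbb B_k$ be a maximal antichain, let $s\in P$, and let $m\ge k$ be at least the level of $s$. By (5.1), there is $u\in X_m\cap\rho$ with $\pi_u(s_{m+1})>0$. The elements $c(u)$, for $c\in\mathcal A$, have join $1$ in $B_u$, and hence in $B_{u\rho}$. So $s_{m+1}\wedge c$ is $(m+1)$-positive for some $c\in\mathcal A$. This gives an extension of $s$ that puts $c$ into the filter.

(b) Clearly $s=(k,d,C)$ forces $d$ and every $C_i$ into the filters. Conversely, suppose $t\in P$ forces this, and let $m$ be at least the levels of $s$ and $t$. Then $t_m\wedge\neg s_m$ is not $m$-positive, since otherwise an extension of $t$ would force $\neg s_m$. So $t_m\wedge s_m$ is $m$-positive. With the meet of the two constraints, it gives a common extension of $s$ and $t$.

(c) The first assertion follows from (5.1) and the $\rho$-cc of each $B_{u\rho}$. Given $\rho^+$ many members of $P$, we can extend $\rho^+$ of them to a common successor level, so two are compatible. Finally $|P|\le2^\rho$, so $|B|\le(2^\rho)^\rho=\rho^*$. ∎

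In a generic extension, let $u_k$ be the unique $u\in X_k\cap\rho$ with $1_u$ in the generic. The sequence $\langle u_k:k<l\rangle$ is increasing by (I1). It is cofinal in $\rho$, since a positive element stays positive when its values on a bounded set are replaced by $0$.

The next lemma is our form of the Prikry property.

**Lemma 5.5.** *For every $c\in B$ and $k<l$ there are $d\in\mathbb B_k$ and a constraint $C$ on $[k,l)$ with $\bigwedge C\le(c\leftrightarrow d)$.*

*Proof.* Fix a successor ordinal $m\in(k,l)$. Consider the $m$-positive $a$ for which some constraint $C$ on $[m,l)$ satisfies $a\wedge\bigwedge C\le c$. Choose a maximal family $\langle a_\xi:\xi<\chi\rangle$ of these, no two having $m$-positive meet. Let $C^\xi$ be the corresponding constraints. By Lemma 5.4(c), we may take $\chi\le\rho$.

Define $c_m\in\mathbb B_m$ by
$$c_m(u)=\bigvee_{\xi<\min(u,\chi)}a_\xi(u).$$
Let $C^{(m)}$ be the diagonal meet of the $C^\xi$, using $1$ for indices $\ge\chi$. Then
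$$c_m\wedge\bigwedge C^{(m)}\le c.\tag{5.2}$$
Indeed, a generic containing the left side contains $a_\xi$ for some $\xi<u_m$. Since $\xi<u_i$ for all $i\ge m$, it also contains every $C^\xi_i$.

Each $a_\xi$ is below $c_m$ on a $U_m$-large set. So maximality gives:
$$\text{if }(m,a,C')\in P\text{ is below }c,\text{ then }a\wedge c_m\text{ is }m\text{-positive.}\tag{5.3}$$

By Lemma 5.3(b) and (S2), there are $d_m\in\mathbb B_k$ and a constraint on $[k,m+1)$ whose meet is below $c_m\leftrightarrow d_m$. Combine these constraints and the $C^{(m)}$, for all successor $m\in(k,l)$, into one constraint $C$ on $[k,l)$. This is possible because $l<\rho$. Put $d=\bigvee_m d_m$.

By (5.2), $d\wedge\bigwedge C\le c$. Suppose that $c\wedge\neg d\wedge\bigwedge C>0$. Take $(m,a,C')\in P$ below this element, with $m>k$ a successor. By (5.3), $(m,a\wedge c_m,C')$ is an extension of it. This extension lies below $c_m\wedge\bigwedge C\le d_m\le d$, a contradiction. ∎

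**Lemma 5.6.** *$B$ is the algebra of a condition $p_\rho\le p$ of height $\rho$ satisfying (I1) and (I2).*

*Proof.* Requirement (I1) holds by construction.

*Labels.* In a generic extension, let $Z_k$ be the set of $\xi<\delta_{p_{u_k}}$ such that $x_{p_{u_k}}(\xi)$ is in the generic. By (I2) at earlier levels, the characteristic functions of the $Z_k$ extend one another. For $\xi<\rho$, let the $\xi$-th label of $B$ be $[\![\xi\in\bigcup_kZ_k]\!]$. Then append an enumeration of $B$. Each map $B_u\to B|1_u$ preserves labels.

*Tameness.* Let $u\in X_k\cap\rho$ and $0<b\le1_u$. Choose $(m+1,a,C)\in P$ below $b$, with $m>k$. By (5.1), choose $u'\in X_m\cap\rho$ with $\pi_{u'}(a)>0$.

For $c\in B$, let $d\in\mathbb B_{m+1}$ be given by Lemma 5.5, and put $r_1(c)=\pi_{u'}(d)$. By Lemma 5.4(b), any two choices of $d$ agree $U_{m+1}$-almost everywhere. So $r_1:B\to B_{u'\rho}$ is well defined.

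Since constraints are closed under meets of fewer than $\rho$ members, $r_1$ is a homomorphism that preserves joins of fewer than $\rho$ elements. It satisfies $r_1(c)=c(u')$ for $c\in\mathbb B_m$. Moreover
$$0<\pi_{u'}(a)\le r_1(b)\le1_u(u').$$

By (I2) for $u'$ and Lemma 4.4, we have $\tilde p_{u'}[\rho]\,|\,1_u(u')\le p_u$. So some $T\in\mathcal T_u$ forces a $u$-retraction $r_2$ that witnesses the tameness of this extension at $r_1(b)$. Then $r_2\circ r_1$, restricted to $B|1_u$, witnesses the $u$-tameness of $B_u\to B|1_u$ at $b$.

*Gaps.* By Lemma 4.2, the extension by $B$ has the same subsets of $u_k^*$ as the intermediate extension by $B_{u_k}$. So each $u_k$ is a cardinal, and all gaps below it lie in $[n_0,n_1]$. Since $\rho=\sup_ku_k$, the same holds for $\rho$.

With Lemma 5.4(c), this shows that $p_\rho$ is a condition satisfying (I2). Finally $p_\rho\le p$ by Lemma 4.4(c), applied to the elements $1_u$ for $u\in X_0\cap\rho$. ∎

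This completes the recursion. Put $q=p_\alpha$. A $B_q$-generic ultrafilter gives the increasing cofinal sequence $\langle u_k:k<\gamma\rangle$.

For $u=u_k$ and $v=u_{k+1}$, it induces a generic on $B_{uv}$, and hence on the algebra of $\tilde p_u$. That generic contains some $b'$ with $q'=\tilde p_u|b'\in D_{k,u}$. The height of $q'$ is $\mu_u<\alpha$. The image $b$ of $b'$ in $B_q|(1_u\wedge1_v)$ lies in the generic, and $q|b\le q'$ by (I2) and Lemma 4.4. This proves Proposition 5.1. ∎

## 6. Proof of Theorem A

Let $\mathcal G$ be $\mathbb F$-generic over $W$. For $p\in\mathcal G$, put
$$G_p=\{b\in B_p: e_{pq}(b)=1\text{ for some }q\le p\text{ in }\mathcal G\}.$$
By Lemma 4.4(b) and density, $G_p$ is a $W$-generic ultrafilter, and $p|b\in\mathcal G$ for each $b\in G_p$. If $q\le p$ are both in $\mathcal G$, then $G_p=e_{pq}^{-1}G_q$. By Lemma 4.5, the heights of members of $\mathcal G$ are unbounded in $\kappa$.

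*Short sequences.* Let $\dot f$ name a function from a limit ordinal $\gamma<\kappa$ to the ordinals. Let $D_{k,\xi}$ consist of the conditions that decide $\dot f(k)$. By density, $\mathcal G$ contains a condition $q$ as in Proposition 5.1. Then
$$f(k)=\beta\iff\exists b\in G_q\ \ q|b\Vdash\dot f(k)=\beta .$$
So $f\in W[G_q]$. Since $|B_q|<\kappa$, it follows that $\kappa$ remains regular.

*Cardinal arithmetic.* By the previous paragraph and Lemma 4.2, for every $p\in\mathcal G$,
$$\mathcal P(\mu_p^*)^{W[\mathcal G]}=\mathcal P(\mu_p^*)^{W[G_p]}.\tag{6.1}$$
In $W[G_p]$ we have $2^{\mu_p}=\mu_p^*<\kappa$. So the cardinals $\le\mu_p$ and their gaps are the same in the two models. This proves clause (1), and shows that $\kappa$ is inaccessible.

*Stationarity.* Let $\delta<\kappa$ be regular in $W[\mathcal G]$, let $n\in[n_0,n_1]$, and let $\dot C$ name a club in $\kappa$. Let $D_{k,\xi}$ be the dense open set of conditions $s$ that force $\dot C\cap(\xi,\mu_s)\neq\emptyset$.

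Take $q\in\mathcal G$ as in Proposition 5.1, with $\gamma=\delta$. Its height $\alpha$ is a limit point of $C$ and has cofinality $\delta$. By (4.1) and (6.1), $\alpha$ is a cardinal with gap $h(\alpha)=n$. This proves clause (2). ∎

## 7. Proof of Theorem B

Theorem A gives the consistency of (2) from (1). Trivially (2) implies (3), and (2′) implies (3′).

**From (1′) to (2′).** Run the construction with $\kappa=\mathrm{Ord}$ and $n_0=n_1=n$, using definable clubs and definable dense classes. Now $\mathbb P$ is an Easton class forcing. As usual, $W$ satisfies ZFC with a predicate for $V$, and the factor analysis applies to set-sized initial segments. Three points need comment.

First, the $\kappa$-cc of $\mathbb P$ was used to keep $S_{n,\gamma}$ stationary. Given a name for a definable club of $(W,V)$, there is a definable club of $\alpha$ in $V$ with the following property: for each $\xi<\alpha$, every condition in $\mathbb P\cap V_\alpha$ has an extension in $V_\alpha$ that forces the named club to meet $(\xi,\alpha)$. For inaccessible $\alpha$, the poset $\mathbb P\cap V_\alpha=\mathbb P_{<\alpha}$ is a complete suborder of $\mathbb P$. So every inaccessible $\alpha$ with this property is forced into the named club.

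Second, Section 5.1 does not need global choice. Choose $\alpha$ so that $W_\alpha$ contains witnesses to Lemma 4.6 for all its conditions, and then choose the witnesses within $W_\alpha$.

Third, Proposition 5.1 shows that $\mathbb F$ is *pretame*. That is, for every condition $p$ and every definable set-indexed sequence of dense classes $D_k$, there are $q\le p$ and a sequence of sets $d_k\subseteq D_k$, each predense below $q$. For open $D_k$, take $d_k=D_k\cap W_\alpha$; the general case follows by Collection. Pretame class forcing satisfies the forcing theorem and preserves ZFC without Power Set [F, Chapter 2]. The argument of Section 6 then gives (6.1). This yields Power Set and the required cardinal arithmetic.

**Lower bounds.** If there is an inner model with a strong cardinal, then there is one that also satisfies GCH. By the remark after Lemma 2.1, its strong cardinal $\kappa$ satisfies $\mathsf H_n(\kappa)$ there. This gives (1), and its $V_\kappa$ gives (1′).

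Otherwise, let $K$ be the core model. It is definable and satisfies GCH. Let $o(\alpha)$ be the order type of the total extenders with critical point $\alpha$ on its sequence. We use the following case of [GMi, Theorem 1]:

> If $\alpha$ is a strong limit cardinal, $\omega_1<\operatorname{cf}\alpha=\delta<\alpha$, and $2^\alpha\ge\alpha^{+n}$ with $2\le n<\omega$, then $o(\alpha)\ge\alpha^{+n}+\delta$.

Such an $\alpha$ carries a $\delta$-chain of $n$-extenders in $K$. To see this, work in $K$. For $k<\delta$, let $F_k$ be the $(\alpha^{+n}+k)$-th total extender on $\alpha$, and put $E_k=F_k{\restriction}\alpha^{+n}$. By coherence and (F1), each $E_k$ is an $n$-extender.

For $k<l$, coherence also shows that $E_k$ is definable in $M_{F_l}$ from $\alpha$, $k$ and the extender sequence. So $E_k$ is in the range of the factor map $M_{E_l}\to M_{F_l}$. By (F1), $E_k\in M_{E_l}$.

Now assume (3). For each regular $\delta$ with $\omega_1<\delta<\kappa$, every club in $\kappa$ contains a singular strong limit $\alpha$ of cofinality $\delta$ with $2^\alpha\ge\alpha^{+n}$. Hence $K\models\mathsf H_n(\kappa)$. The same argument with definable club classes shows that (3′) implies $K\models\mathsf H_n(\mathrm{Ord})$. ∎

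The last argument also applies to clause (2) of Theorem A with $n=n_1$. So the hypothesis of Theorem A has optimal consistency strength for every pair $n_0\le n_1$.
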